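\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\e}{\epsilon}

\title{Asymptotic Data for Gowdy Spacetimes\\ in the Expanding Direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
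We study the expanding direction of $\mathbb T^3$-Gowdy vacuum spacetimes, with no polarization or smallness assumption. In the polarized case, where the main equation is linear, Jurke and Ringström showed that solutions are parametrized by data at infinite expansion. Here we solve the corresponding problem in the general, nonlinear case. Every solution of the Gowdy wave map equation is asymptotic to an orbit of a one parameter group of isometries, which carries two free waves whose polarizations rotate logarithmically in time. We obtain expansions of all orders, and we prove that the map from Cauchy data to asymptotic data is a diffeomorphism, with no loss of derivatives. The results hold for all symmetric targets of non-compact type, and hence in all spacetime dimensions at least four.

As an application, we parametrize the Gowdy metrics by their asymptotics and characterize the wave maps that approach a spatially homogeneous solution. This answers two questions of Ringström, and shows that such behavior is non-generic.
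\end{abstract}

\section{Introduction}

The subject of this paper is the late time behavior of Gowdy spacetimes with toroidal topology. These are vacuum solutions of Einstein's equations which describe plane gravitational waves in a closed universe; see \cite{gowdy,chrusciel}. They exist for all values $t\in(0,\infty)$ of an areal time coordinate \cite{moncrief}, with a big bang at $t=0$. Since space is compact, the waves do not disperse, and they collide infinitely many times as $t\to\infty$. We look for \emph{asymptotic data} in this limit. By this we mean quantities which describe the asymptotics of every solution, can be freely prescribed, and determine the solution uniquely.

For polarized spacetimes the problem is solved. The main equation is then $P_{tt}+t^{-1}P_t-P_{\theta\theta}=0$. Jurke \cite{jurke} showed that $P=c_1\ln t+c_2+t^{-1/2}\nu+O(t^{-3/2})$, where $\nu$ is a free wave with zero mean. Ringström \cite{R05} showed that $c_1$, $c_2$ and $\nu$ can be prescribed, and that they determine $P$.

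In general, the main equation is a wave map equation into the hyperbolic plane. Berger \cite{berger} derived formal expansions around its spatially homogeneous solutions. The principal rigorous results are due to Ringström \cite{R04}. He proved that the energy decays like $1/t$, and that the loop defined by the solution at time $t$ lies within $O(t^{-1/2})$ of a point, a circle, a horocycle or a curve equidistant from a geodesic. He also determined the motion along this curve. In particular, a solution need not behave like a spatially homogeneous one. Higher derivatives and curvature are estimated in \cite{R06a}, energy decay is extended to a wider class of equations in \cite{R06b}, and weakly regular solutions are treated by LeFloch and Smulevici in \cite{LS}. These results bound the size of the waves. To our knowledge, the asymptotic profile of the waves has not been identified, and unpolarized solutions have not been parametrized by data at $t=\infty$.

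In what follows we do both, for arbitrary data. The interaction of the waves turns out to be of long range, so that the asymptotics contain logarithmic corrections, as in the modified scattering theory for the cubic Schrödinger equation \cite{ozawa,HN}. Here the corrections are rotations, generated by the angular momenta of the left and right moving waves. The same angular momenta bend the curve found in \cite{R04}. This allows us to answer two questions raised in the introduction of \cite{R04}: for which solutions is the curve a geodesic, and for which does the circle degenerate to a point?

There are related results in the direction of the singularity. Gowdy spacetimes with prescribed data at $t=0$ are constructed in \cite{KR,rendall}, and the generic behavior is described in \cite{R09}. For linear systems of wave equations on cosmological backgrounds, asymptotic data are studied in \cite{R20,FG}.

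\subsection{The Gowdy equations}

Let $G$ be a closed connected subgroup of $\mathrm{GL}_m(\R)$ which is invariant under transposition. Its Lie algebra splits as $\fg=\fk\oplus\fp$ into antisymmetric and symmetric matrices. Let $K:=G\cap \mathrm O(m)$, and assume that $G=\exp(\fp)K$. We write $X\cdot Y:=\tr(XY^T)$ and $t^X:=\exp(X\ln t)$. The manifold
\[
N:=\exp(\fp)=\{gg^T:g\in G\},\qquad |\delta M|_N^2:=\tfrac14\tr\big((M^{-1}\delta M)^2\big),
\]
is a complete, simply connected symmetric space of non-positive curvature. The group $G$ acts on it by the isometries $M\mapsto gMg^T$, and $\xi\mapsto e^{2\xi}$ is the Riemannian exponential map at the identity. Every product of a Euclidean space and a symmetric space of non-compact type is of this form, up to a rescaling of the irreducible factors, which does not affect the equation below; see \cite{helgason}.

Let $S^1=\R/2\pi\mathbb Z$. We consider maps $M:(0,\infty)\times S^1\to N$ which satisfy
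\begin{equation}\label{pde}
\partial_t(tM_tM^{-1})=\partial_\theta(tM_\theta M^{-1}).
\end{equation}
In terms of the Levi-Civita connection of $N$, this is $\nabla_tM_t-\nabla_\theta M_\theta+t^{-1}M_t=0$.

We denote the mean over $S^1$ by $\av{\cdot}$. Throughout, $k\ge2$ is an integer, $H^k:=H^k(S^1,\fp)$ has norm $\|\cdot\|_k$, and $H^k_0$ is the subspace of functions with zero mean. By means of the chart $M=e^{2\xi}$, we identify the space $\mathcal C_k$ of Cauchy data $(M,M_t)$ with $H^k\times H^{k-1}$. Every element of $\mathcal C_k$, posed at $t=1$, gives rise to a global solution; see Lemma~\ref{global}. We call these the \emph{$H^k$ solutions}. By \eqref{pde}, the \emph{charge}
\[
J:=\tfrac t2\av{M_tM^{-1}}\in\fg
\]
of a solution is independent of $t$.

\begin{example}
Let $G=\mathrm{SL}_m(\R)$ with $m\ge2$. For the metric
\begin{equation}\label{metric}
t^{-(m-1)/m}e^{\lambda/2}(-dt^2+d\theta^2)+t^{2/m}M_{ij}\,dx^idx^j
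\end{equation}
on $(0,\infty)\times S^1\times\mathbb T^m$, the vacuum equations reduce to \eqref{pde} and
\begin{equation}\label{constraints}
\lambda_t=2t\big(|M_t|_N^2+|M_\theta|_N^2\big),\qquad \lambda_\theta=4t\,(M_t,M_\theta)_N.
\end{equation}
We call smooth solutions of this form \emph{Gowdy metrics}. The $\mathbb T^3$-Gowdy spacetimes of \cite{R04} are the case
\[
m=2,\qquad M=\begin{pmatrix}e^P&e^PQ\\ e^PQ&e^PQ^2+e^{-P}\end{pmatrix}.
\]
\end{example}

\subsection{Results}

We first describe the form of the expansions.

\begin{definition}
A function of $t$ with values in a Banach space is \emph{oscillatory} if it is a finite sum $\sum_\omega t^{i\omega}f_\omega(t)$, where $\omega\in\R$, and the $f_\omega$ are continuous $2\pi$-periodic functions with values in the complexified space. A function $x$ has an \emph{expansion of order $n$} if there are oscillatory functions $x_j$ such that
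\[
x(t)=\sum_{j=0}^{n-1}t^{-j/2}x_j(t)+O(t^{-n/2})\qquad\text{as }t\to\infty.
\]
If this holds for all $n$, then $x$ has a \emph{complete expansion}. The $x_j$ are unique by Lemma~\ref{unique}.
\end{definition}

For $a\in H^k_0$, define
\begin{equation}\label{spin}
S_a:=\av{[a,a']}\in\fk,\qquad c_a:=\tfrac43(1+2\ad S_a)^{-1}\av{[a,[a,a']]}\in\fp.
\end{equation}
We think of $S_a$ as the angular momentum of a wave with profile $a$. The operator $\ad S_a$ is antisymmetric on $\fp$. Hence the inverse in \eqref{spin} exists, and $t^{-\ad S_a}$ is a rotation of $\fp$. The space of asymptotic data is
\[
\mathcal D_k:=N\times\fp\times H^k_0\times H^k_0.
\]
To $(p,v,a,b)\in\mathcal D_k$ we associate
\begin{align}
g_\infty(t)&:=p^{1/2}\,t^{\,v+S_a+S_b},\nonumber\\
\chi_1(t,\theta)&:=t^{-\ad S_a}\big(a(t+\theta)+c_a\big)+t^{-\ad S_b}\big(b(t-\theta)+c_b\big).\label{chi1}
\end{align}

\begin{definition}\label{data}
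A solution $M$ of \eqref{pde} has \emph{asymptotic data} $(p,v,a,b)$ if its charge is
\begin{equation}\label{charge}
J=p^{1/2}(v+S_a+S_b)p^{-1/2},
\end{equation}
and if the $\fp$-valued function $\chi$ defined by $M=g_\infty e^{2\chi}g_\infty^T$ satisfies $\sup_\theta|t^{1/2}\chi-\chi_1|\to0$ as $t\to\infty$.
\end{definition}

\begin{theorem}\label{asymptotics}
Every $H^k$ solution of \eqref{pde} has unique asymptotic data $(p,v,a,b)\in\mathcal D_k$. Moreover, $(\chi,\chi_t)$ has a complete expansion in $H^k\times H^{k-1}$, and there is a constant $C$, depending on the solution, such that for $t\ge1$,
\begin{equation}\label{leading}
\|t^{1/2}\chi-\chi_1\|_k+\big\|t^{1/2}\chi_t-t^{-\ad S_a}a'(t+\cdot)-t^{-\ad S_b}b'(t-\cdot)\big\|_{k-1}\le Ct^{-1/2}.
\end{equation}
\end{theorem}

\begin{remark}
Condition \eqref{charge} is needed for uniqueness. For $m=2$, the solutions $P=-\delta\ln t$, $Q=Q_0$ with different constants $Q_0$ are at distance $O(t^{-\delta})$ from each other, and $\delta$ can be arbitrarily large. Thus no estimate of a fixed order distinguishes between all solutions.
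\end{remark}

Our second result says that the data can be prescribed, and that they determine the solution.

\begin{theorem}\label{diffeo}
The map $\mathcal S:\mathcal C_k\to\mathcal D_k$, which takes Cauchy data at $t=1$ to asymptotic data, is a $C^\infty$ diffeomorphism for every $k\ge2$. It restricts to a homeomorphism between smooth Cauchy data and smooth asymptotic data, in the $C^\infty$ topology.
\end{theorem}

We then apply these results to the metrics \eqref{metric}.

\begin{theorem}\label{spacetime}
Let $G=\mathrm{SL}_m(\R)$, and let $M$ be a smooth solution of \eqref{pde} with asymptotic data $(p,v,a,b)$. Then \eqref{constraints} has a solution on $(0,\infty)\times S^1$ if and only if
\begin{equation}\label{matching}
\av{|a'|^2}=\av{|b'|^2}.
\end{equation}
For each such solution $\lambda$ there is a $\lambda_\infty\in\R$ such that, in every Sobolev norm,
\begin{equation}\label{lambda}
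\lambda=4\int_0^{t+\theta}|a'|^2+4\int_0^{t-\theta}|b'|^2+2\big(|v|^2-2S_a\cdot S_b\big)\ln t+\lambda_\infty+O(t^{-1/2}).
\end{equation}
This gives a bijection between Gowdy metrics and smooth data $(p,v,a,b,\lambda_\infty)$ satisfying \eqref{matching}.
\end{theorem}

Let $d$ denote the distance in $N$. We say that $M$ \emph{approaches a homogeneous solution} if there is a solution $\bar M(t)$ of \eqref{pde}, independent of $\theta$, such that $\sup_\theta d(M(t,\theta),\bar M(t))\to0$.

\begin{theorem}\label{generic}
A solution with asymptotic data $(p,v,a,b)$ approaches a homogeneous solution if and only if $[S_a+S_b,v]=0$. It converges to a point of $N$ if and only if $v=0$. For every $m\ge2$, the Gowdy metrics for which $M$ does not approach a homogeneous solution form an open and dense set, in the $C^\infty$ topology of the data at $t=1$.
\end{theorem}

For $m=2$, the first condition means that $v=0$ or $S_a+S_b=0$. This is the answer to the two questions mentioned above.

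\subsection{Outline}

In Section~\ref{reduction}, we describe the solution in a frame which moves with the barycenter of the loop $M(t,\cdot)$, and we prove decay of the energy. We then write \eqref{pde} as an ODE in a Hilbert space. The orbits $t^J$ can depend very sensitively on $J$. The main point is that the conservation of $J$ allows us to factor them out exactly, so that the remaining leading order dynamics consist of rotations. In Section~\ref{odeanalysis}, we analyze a class of ODEs with this property. In Section~\ref{pdeanalysis}, we show that all solutions of \eqref{pde} give bounded solutions of the ODE, and we deduce Theorems~\ref{asymptotics} and \ref{diffeo}. Theorems~\ref{spacetime} and \ref{generic} are proved in Section~\ref{application}.

\section{Reduction to an ODE}\label{reduction}

\subsection{Normal coordinates and the barycenter}

For $\xi\in\fp$, the operator $L:=\ad\xi$ is symmetric on $\fg$, and it maps $\fp$ to $\fk$ and $\fk$ to $\fp$. Define
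\begin{gather*}
\sA:=\frac{\sinh 2L}{2L}=1+\tfrac23L^2+O(L^4),\qquad \sB:=L\coth L=1+\tfrac13L^2+O(L^4),\\
\sC:=\frac{\sinh^2L}{L}=L+O(L^3).
\end{gather*}
These operators depend analytically on $\xi$. The first two preserve $\fp$ and satisfy $\sA\ge1$ and $1\le\sB\le1+L^2/3$, while $\sC$ maps $\fp$ to $\fk$. If $H=e^{2\xi}$, and $\delta H$ is the variation caused by a variation $\eta$ of $\xi$, then the formula for the derivative of the exponential gives
\begin{equation}\label{dexp}
\tfrac12\delta H\,H^{-1}=\frac{e^{2L}-1}{2L}\eta=\sA\eta+\sC\eta,\qquad |\delta H|_N=\Big|\frac{\sinh L}{L}\eta\Big|\ge|\eta|.
\end{equation}
In particular, for $u\in\fp$ and $\kappa\in\fk$,
\begin{equation}\label{killing}
\delta H=(u+\kappa)H+H(u+\kappa)^T\quad\text{corresponds to}\quad\eta=\sB u+[\kappa,\xi],
\end{equation}
since then $\delta H\,H^{-1}=(1+e^{2L})u+(1-e^{2L})\kappa$. For $X,Y\in\fp$, let $\Gamma(X,Y):=\sA^{-1}(\partial_X\sA)Y$, where $\partial_X$ is the derivative with respect to $\xi$ in the direction $X$. Then $\Gamma$ is odd in $\xi$, and
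\begin{equation}\label{Gamma}
\Gamma(X,X)=\tfrac23[X,[\xi,X]]+O(|\xi|^3|X|^2).
\end{equation}

We recall the proof of global existence from \cite{moncrief,R04}, since we need the identity on which it rests. Let $\partial_\pm:=\partial_t\pm\partial_\theta$ and $\ell_\pm:=t^{1/2}|\partial_\pm M|_N$. Equation \eqref{pde} says that $\nabla_\mp\partial_\pm M=-t^{-1}M_t$. Hence
\begin{equation}\label{cone}
\partial_\mp\ell_\pm^2=-(\partial_+M,\partial_-M)_N,\qquad |\partial_\mp\ell_\pm|\le\frac{\ell_\mp}{2t}.
\end{equation}

\begin{lemma}\label{global}
Data in $\mathcal C_k$ at any positive time give rise to a unique solution on $(0,\infty)$. The evolution between two times is a smooth diffeomorphism of $\mathcal C_k$. Moreover, $\sup_\theta\ell_\pm=O(t^{1/2})$ as $t\to\infty$.
\end{lemma}

\begin{proof}
For $M=e^{2\xi}$, the symmetric part of \eqref{pde} reads
\[
\xi_{tt}-\xi_{\theta\theta}+t^{-1}\xi_t=\Gamma(\xi_\theta,\xi_\theta)-\Gamma(\xi_t,\xi_t).
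\]
This is equivalent to \eqref{pde}. Indeed, if $X$ is the difference of the two sides of \eqref{pde}, then $XM$ is symmetric. If $X$ is antisymmetric, this means that $XM+MX=0$, so that $X=0$. Since $H^{k-1}$ is an algebra, the semilinear equation is locally well posed in $\mathcal C_k$, with smooth dependence on the data. Solutions continue as long as $\xi$ and its first derivatives are bounded; see \cite{taylor}. By \eqref{cone} and Grönwall's inequality, $\max_\pm\sup_\theta\ell_\pm$ changes at most by a factor $(t_2/t_1)^{1/2}$ between times $t_1\le t_2$. Since $N$ is complete, the lemma follows.
\end{proof}

From now on we center the normal coordinates at the barycenter of the loop, in the sense of Cartan; cf.\ \cite{karcher}. To $(g,\xi,\eta)\in G\times H^k_0\times H^{k-1}$ we associate the Cauchy data
\begin{equation}\label{frame}
M=ge^{2\xi}g^T,\qquad \tfrac12M_tM^{-1}=g(\sA\eta+\sC\eta)g^{-1}.
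\end{equation}
These are invariant under the action $(g,\xi,\eta)\mapsto(gh,h^{-1}\xi h,h^{-1}\eta h)$ of $h\in K$.

\begin{lemma}\label{barycenter}
Formula \eqref{frame} defines a diffeomorphism from $(G\times H^k_0\times H^{k-1})/K$ to $\mathcal C_k$.
\end{lemma}

\begin{proof}
Given Cauchy data and any $g\in G$, \eqref{frame} determines $\xi\in H^k$ and $\eta$ smoothly. The condition $\av\xi=0$ says that $gg^T$ is a critical point of the function $q\mapsto\av{d(q,M)^2}$ on $N$. This function is proper and strictly convex, so it has exactly one critical point. Hence $g$ is determined up to the action of $K$. By \eqref{killing}, replacing $g$ by $ge^{su}$, where $u\in\fp$, changes $\av\xi$ at the rate $-\av\sB u$. Since $\av\sB\ge1$, the implicit function theorem shows that $gg^T$ is a smooth function of $M$, even in the $H^1$ topology.
\end{proof}

Let $M$ be an $H^k$ solution. Choose a $C^1$ curve $g(t)$ such that \eqref{frame} holds with $\av\xi=0$, and write
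\[
t\,g^{-1}\dot g=u+\kappa,\qquad g^{-1}Jg=V+\sigma,\qquad u,V\in\fp,\quad\kappa,\sigma\in\fk.
\]
By \eqref{frame},
\begin{equation}\label{Vsigma}
V=t\av{\sA\eta},\qquad\sigma=t\av{\sC\eta}.
\end{equation}
We call the frame $g$ \emph{adapted} if $\kappa=\sigma$. If $h(t)\in K$, then $gh$ is adapted exactly when $t\dot h=(\sigma-\kappa)h$. Thus adapted frames exist, and they are unique up to a constant element of $K$. From now on, $g$ is adapted.

Let $D_t:=\partial_t+t^{-1}\ad\sigma$. Differentiating $M=ge^{2\xi}g^T$ and using \eqref{killing}, we obtain
\begin{equation}\label{xieq}
D_t\xi=\eta-t^{-1}\sB u,\qquad\text{and hence}\qquad t\av\eta=\av\sB u.
\end{equation}
Conjugating \eqref{pde} by $g^{-1}$ and taking the symmetric part, we obtain
\begin{equation}\label{etaeq}
D_t(\sA\eta)+t^{-1}\sA\eta+t^{-1}[u,\sC\eta]=\partial_\theta(\sA\xi_\theta).
\end{equation}

\subsection{Decay of the energy}

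Define
\[
X_0:=\frac{\sinh L}L\eta,\quad X_1:=\frac{\sinh L}L\xi_\theta,\quad E_i:=\av{|X_i|^2},\quad E:=\tfrac12(E_0+E_1),\quad Z:=\av{\xi\cdot\eta}.
\]
Then $|X_0|=|M_t|_N$ and $|X_1|=|M_\theta|_N$. Averaging \eqref{cone} gives
\begin{equation}\label{energy}
(tE)'=\tfrac12(E_1-E_0),\qquad\text{that is,}\qquad E'=-t^{-1}E_0.
\end{equation}
Since $L\xi=0$, we have $Z=\av{\xi\cdot\sA\eta}$. We differentiate this expression using \eqref{xieq} and \eqref{etaeq}. The terms containing $u$ combine, because $\xi\cdot[u,\sC\eta]=-u\cdot L\sC\eta$ and $\sB\sA-L\sC=\cosh^2L-\sinh^2L=1$. Using also $\sA=\sB(\sinh L/L)^2$, we find that
\begin{equation}\label{virial}
Z'+t^{-1}Z=\av{X_0\cdot\sB X_0}-\av{X_1\cdot\sB X_1}-t^{-2}u\cdot\av\sB u.
\end{equation}
The next proof uses the corrected energy method of \cite{R04}, with $Z$ as the correction. For the hyperbolic plane, the conclusions are contained in \cite{R04}.

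\begin{lemma}\label{decay}
For every $H^k$ solution there is a constant $C$ such that $E\le C/t$ and $\ell_\pm\le C(1+\ln t)$ for $t\ge1$.
\end{lemma}

\begin{proof}
We have $\av\xi=0$, $|\xi_\theta|\le|X_1|$ and $|\eta|\le|X_0|$. Therefore $|Z|\le E$ by Wirtinger's inequality. Also $\sup_\theta|\xi|^2\le CE$, so that $\sB\le1+C_0E$ for some constant $C_0$. For $0<\delta\le1/2$, let $\mathcal E_\delta:=E+\delta Z/t$. Then $|\mathcal E_\delta-E|\le E/(2t)$, and \eqref{energy} and \eqref{virial} give
\[
\mathcal E_\delta'\le-t^{-1}\big((1-\delta-\delta C_0E)E_0+\delta E_1\big)+t^{-2}E.
\]
First take $\delta=(2+C_0E(1))^{-1}$. Since $E$ is non-increasing, we get $\mathcal E_\delta'\le(-2\delta t^{-1}+Ct^{-2})\mathcal E_\delta$. Thus $E=O(t^{-2\delta})$, and $E/t$ is integrable. Taking the parameter equal to $1/2$ instead, we get
\[
\mathcal E_{1/2}'\le\big(-t^{-1}+Ct^{-1}E+Ct^{-2}\big)\mathcal E_{1/2}.
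\]
Hence $E\le C/t$. In other words, $\ell_\pm$ is bounded in $L^2(S^1)$.

Let $n$ be a positive integer and $\tau\in[n,n+1]$. By \eqref{cone} and Lemma~\ref{global},
\[
\ell_-(\tau,x-\tau)\le\ell_-(n,x+n-2\tau)+C.
\]
The $L^2$ bound now gives $\int_n^{n+1}\ell_-(\tau,x-\tau)\,d\tau\le C$, uniformly in $n$ and $x$. By \eqref{cone}, the function $\ell_+(\tau,x-\tau)$ therefore increases by at most $C/n$ on $[n,n+1]$. Summing over $n$ gives the bound for $\ell_+$. The argument for $\ell_-$ is the same.
\end{proof}

\subsection{Decomposition into left and right moving waves}

Let $\e:=t^{-1/2}$ and $\Pi f:=f-\av f$. Define $w\in H^k_0$, $y\in H^{k-1}_0$ and $\nu\in\fp$ by
\[
\xi=\e w,\qquad\eta=\e\tilde y,\qquad\tilde y=y+\e\nu.
\]
Below, $\sA$, $\sB$, $\sC$ and $\Gamma$ are evaluated at $\xi=\e w$. By \eqref{Vsigma} and \eqref{xieq},
\begin{equation}\label{algebraic}
\nu=\av\sA^{-1}\big(V-\e^{-1}\av{(\sA-1)y}\big),\qquad u=\av\sB^{-1}\nu,\qquad\sigma=\e^{-1}\av{\sC\tilde y}.
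\end{equation}
We regard these as functions of $(\e,V,w,y)$. As long as $|V|$, $\sup|w|$ and $\|y\|_0$ are bounded,
\begin{equation}\label{uexp}
u=V-\tfrac23\e\av{[w,[w,y]]}+O(\e^2),\qquad\sigma=\av{[w,y]}+O(\e^2).
\end{equation}
The map $(\xi,\eta)\mapsto\sA\eta$ commutes with conjugation by $K$. Therefore $D_t(\sA\eta)=\sA\big(D_t\eta+\Gamma(D_t\xi,\eta)\big)$. We use this to solve \eqref{etaeq} for $D_t\eta$, and we apply $\Pi$ to the result and to \eqref{xieq}. This gives
\begin{equation}\label{wy}
w_t=y+t^{-1}f_1,\qquad y_t=w_{\theta\theta}+t^{-1}f_2,
\end{equation}
where
\begin{equation}\label{f}
\begin{split}
f_1&:=\tfrac12w-[\sigma,w]-\e^{-1}\Pi(\sB-1)u,\\
f_2&:=-\tfrac12y-[\sigma,y]+\Pi\Big(\e^{-1}\Gamma(w_\theta,w_\theta)-\e^{-1}\Gamma(\tilde y-\e\sB u,\tilde y)-\sA^{-1}[u,\sC\tilde y]\Big).
\end{split}
\end{equation}
Next, define $\alpha(t,\cdot),\beta(t,\cdot)\in H^k_0$ by
\begin{equation}\label{waves}
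w(t,\theta)=\alpha(t,t+\theta)+\beta(t,t-\theta),\qquad y(t,\theta)=\alpha'(t,t+\theta)+\beta'(t,t-\theta),
\end{equation}
where the prime denotes the derivative in the second argument. Finally, we factor out the motion generated by the charge, by setting
\[
\psi:=t^{-J}g=g\,t^{-(V+\sigma)}.
\]
Since $J$ is constant and $g$ is adapted, we have $t\psi^{-1}\dot\psi=(u+\sigma)-(V+\sigma)$ and $t\,\partial_t(V+\sigma)=-[u-V,V+\sigma]$. Together with \eqref{wy}, this yields
\begin{equation}\label{system}
\begin{aligned}
t\dot\psi&=\psi(u-V),&\qquad t\,\partial_t\alpha(t,x)&=\tfrac12\big(f_1+\partial_\theta^{-1}f_2\big)\big|_{\theta=x-t},\\
t\dot V&=-[u-V,\sigma],&\qquad t\,\partial_t\beta(t,x)&=\tfrac12\big(f_1-\partial_\theta^{-1}f_2\big)\big|_{\theta=t-x},
\end{aligned}
\end{equation}
where $\partial_\theta^{-1}$ denotes the primitive with zero mean. This is a closed system for
\[
z:=(\psi,V,\alpha,\beta)\in\mathcal B:=\R^{m\times m}\times\fp\times H^k_0\times H^k_0.
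\]
Its right hand side depends on $t$ through $\e$, and through the translations by $t$. Treating these as independent variables $\e$ and $\tau$, we write \eqref{system} as
\begin{equation}\label{ode}
t\dot z=F(t^{-1/2},t,z).
\end{equation}

\begin{definition}
Let $B_\rho$ be the open ball of radius $\rho$ about the origin in a real Hilbert space $\mathcal B$. A $\mathcal B$-valued map $F(\e,\tau,z)$ is \emph{regular} if the following holds. For each $\rho$ there is an $\e_\rho>0$ such that $F$ is defined and continuous on $(-\e_\rho,\e_\rho)\times\R\times B_\rho$. On this set, $F$ is $2\pi$-periodic in $\tau$ and smooth in $(\e,z)$, and $F$ and each of its derivatives in $(\e,z)$ are bounded. Finally, each $\partial_\e^jF(0,\tau,z)$ is a polynomial in $z$, of degree bounded independently of $\tau$.
\end{definition}

No differentiability in $\tau$ is required. The derivatives of a regular map, applied to fixed vectors, are continuous in all variables, since they are locally uniform limits of difference quotients.

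Let $\mathcal Z:=\{z\in\mathcal B:\psi\in G\}$. The group $K$ acts isometrically on $\mathcal B$ by
\[
z\mapsto(\psi h,\,h^{-1}Vh,\,h^{-1}\alpha h,\,h^{-1}\beta h).
\]

\begin{lemma}\label{correspondence}
The map $F$ in \eqref{ode} is regular and commutes with $K$. For each $t>0$, the change of variables above defines a diffeomorphism $\Theta_t:\mathcal Z/K\to\mathcal C_k$. The solutions of \eqref{ode} which meet $\mathcal Z$ are exactly those that arise from $H^k$ solutions of \eqref{pde} with an adapted frame.
\end{lemma}

\begin{proof}
The negative powers of $\e$ in \eqref{algebraic} and \eqref{f} are removable, since $\sA-1$, $\sB-1$, $\sC$ and $\Gamma$ vanish at $\xi=0$. We have $\av\sA,\av\sB\ge1$, and $H^{k-1}$ is an algebra. Composition with a smooth function is a smooth operation on $H^k$, with derivatives that are bounded on bounded sets. Thus $u$, $\sigma$, $f_1\in H^k_0$ and $f_2\in H^{k-1}_0$ are smooth functions of $(\e,V,w,y)$ with the same property. Their Taylor coefficients in $\e$ are polynomials. The translations are isometric, strongly continuous and $2\pi$-periodic, so $F$ is regular. All the formulas are equivariant.

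For fixed $t$, the map $(g,\xi,\eta)\mapsto z\in\mathcal Z$ has a smooth inverse. It is given by \eqref{waves}, \eqref{algebraic} and $g=\psi t^{V+\sigma}$. Lemma~\ref{barycenter} thus yields $\Theta_t$.

An $H^k$ solution with an adapted frame gives a continuous curve in $\mathcal Z$ which solves \eqref{ode} in the sense of distributions. Since $F$ is continuous, the curve is a $C^1$ solution in $\mathcal B$. Such a solution passes through every point of $\mathcal Z$ at every time. By uniqueness for \eqref{ode}, there are no others.
\end{proof}

To leading order, the dynamics are governed by the average
\[
\bar F(z):=\frac1{2\pi}\int_0^{2\pi}F(0,\tau,z)\,d\tau.
\]

\begin{lemma}\label{average}
We have $\bar F(z)=A_zz$, where $A_z:=\operatorname{diag}(0,0,-\ad S_\alpha,-\ad S_\beta)$.
\end{lemma}

\begin{proof}
Let $\e=0$. Then $u=V$, so the first two components of $F$ vanish. Since $[\alpha,\beta']+[\beta,\alpha']=-\partial_\theta[\alpha,\beta]$, we have
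\begin{equation}\label{totalspin}
\av{[w,y]}=S_\alpha+S_\beta.
\end{equation}
Using \eqref{Gamma} and $w_\theta=\alpha'-\beta'$, we find that the $x$ derivative of the third component of $F$ is
\[
-\tfrac12\beta'-[S_\alpha+S_\beta,\alpha']-\tfrac23\Pi\Big([\alpha',[\alpha+\beta,\beta']]+[\beta',[\alpha+\beta,\alpha']]\Big).
\]
Here $\alpha$ is evaluated at $x$ and $\beta$ at $2\tau-x$. Averaging in $\tau$ is therefore the same as averaging over the argument of $\beta$, and it commutes with $\Pi$. The terms which are linear in $\beta$ average to zero. An integration by parts gives
\begin{equation}\label{parts}
\av{\ad\beta\,\ad\beta'}=-\av{\ad\beta'\,\ad\beta}=\tfrac12\ad S_\beta.
\end{equation}
Hence the expression in the large parentheses has average $[\alpha',S_\beta]-\frac12[S_\beta,\alpha']=-\frac32[S_\beta,\alpha']$. The total is $-[S_\alpha,\alpha']$. The reflection $\theta\mapsto-\theta$ interchanges $\alpha$ and $\beta$, which gives the fourth component.
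\end{proof}

\section{ODE analysis}\label{odeanalysis}

In this section we consider \eqref{ode} in an arbitrary real Hilbert space $\mathcal B$. We assume that $F$ is regular and that $\bar F(z)=A_zz$, where $z\mapsto A_z$ is a continuous polynomial with values in the bounded antisymmetric operators. We also assume that for each $\zeta\in\mathcal B$, the operator $A=A_\zeta$ has finite spectrum and satisfies
\begin{equation}\label{equivariance}
A_{e^{sA}z}=e^{sA}A_ze^{-sA}
\end{equation}
for all $s$ and $z$. By Lemmas~\ref{correspondence} and \ref{average}, the system \eqref{system} has these properties.

By \eqref{equivariance}, the flow of $\bar F$ is $\Phi_s(z)=e^{sA_z}z$. It preserves the norm. Duhamel's formula shows that, on each ball,
\begin{equation}\label{flow}
\|D^j\Phi_s\|\le C_j(1+|s|)^j.
\end{equation}

We remove the oscillating part of $F$ by the classical averaging transformation; cf.\ \cite{SVM}. Let
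\[
W(\tau,z):=\int_0^\tau\big(F(0,\tau',z)-\bar F(z)\big)\,d\tau',\qquad\hat z:=z-\e^2W(t,z),
\]
where $\e=t^{-1/2}$. The map $W$ is regular, and it is $C^1$ in $(\tau,z)$. Every solution of \eqref{ode} satisfies
\begin{equation}\label{hat}
t\,\partial_t\hat z=\bar F(z)+F(\e,t,z)-F(0,t,z)+\e^2W(t,z)-\e^2D_zW(t,z)F(\e,t,z).
\end{equation}
Given $\rho$, the contraction principle shows that for small $\e$, the map $z\mapsto z-\e^2W(\tau,z)$ is a diffeomorphism of $B_{2\rho}$ onto an open set containing $B_\rho$. Implicit differentiation shows that the inverse is regular. For bounded solutions and large $t$, equation \eqref{ode} is therefore equivalent to
\begin{equation}\label{normal}
t\,\partial_t\hat z=\bar F(\hat z)+\e R(\e,t,\hat z),
\end{equation}
where $R$ is regular. Now let $x:=\Phi_{-s}(\hat z)$, where $s=\ln t$, and use $r:=t^{-1/4}$ as the time variable. Then \eqref{normal} becomes
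\begin{equation}\label{compact}
\frac{dx}{dr}=\mathcal G(r,x):=-4r\,D\Phi_{-s}(\Phi_s(x))\,R(\e,t,\Phi_s(x)).
\end{equation}
By \eqref{flow}, on each ball we have $\mathcal G=O(r|\ln r|)$, and each $x$ derivative of $\mathcal G$ is $O(r|\ln r|^l)$ for some $l$. Setting $\mathcal G(0,x):=0$, we thus obtain an ODE which is non-singular at $r=0$.

\subsection{Asymptotic estimates}

\begin{lemma}\label{unique}
If an oscillatory function $\sum_\omega t^{i\omega}f_\omega(t)$, with distinct $\omega$, tends to zero as $t\to\infty$, then all the $f_\omega$ vanish.
\end{lemma}

\begin{proof}
Fix $\tau$. The function $h(s):=\sum_\omega e^{i\omega s}f_\omega(\tau)$ is Lipschitz, and it tends to zero along the sequence $\ln(\tau+2\pi l)$, whose gaps tend to zero. Hence $h(s)\to0$ as $s\to\infty$, and $f_\omega(\tau)=\lim_{S\to\infty}S^{-1}\int_0^Se^{-i\omega s}h(s)\,ds=0$.
\end{proof}

To obtain expansions, we repeatedly insert an asymptotic estimate into the equation and integrate from infinity. For linear equations, this procedure is used in \cite[Chapter 9]{R20} and, to all orders, in \cite[Section 3]{FG}.

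\begin{proposition}\label{odeexp}
Let $z$ be a bounded solution of \eqref{ode} on an interval $[T,\infty)$. Then $x(t)$ converges to some $\zeta\in\mathcal B$ as $t\to\infty$. Moreover, $z$ has a complete expansion, and
\[
z(t)=t^{A_\zeta}\zeta+O(t^{-1/2}).
\]
We call $\zeta$ the asymptotic data for $z$.
\end{proposition}

\begin{proof}
Since $x$ is bounded, \eqref{compact} shows that the limit exists and that $x-\zeta=O(r^2|\ln r|)$. Let $A:=A_\zeta$ and $\delta:=t^{-A}\hat z-\zeta$. By \eqref{flow}, $\delta=O(t^{-1/2}\ln^2t)=O(t^{-1/4})$.

By \eqref{equivariance}, $\bar F$ commutes with $e^{sA}$. Hence $e^{-sA}\Phi_s$ is the flow of $\bar F-A$, and it fixes $\zeta$. If $\mathcal N:=D\bar F(\zeta)-A$, it follows that $e^{s\mathcal N}=e^{-sA}D\Phi_s(\zeta)$, so that
\begin{equation}\label{linear}
\|e^{s\mathcal N}\|\le C(1+|s|).
\end{equation}
Equation \eqref{normal} gives
\[
t\dot\delta=\mathcal N\delta+f,\qquad f:=\mathcal P(\delta)+\e\,t^{-A}R\big(\e,t,t^A(\zeta+\delta)\big),
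\]
where $\mathcal P$ is a polynomial without constant or linear terms. In particular, $f=O(t^{-1/2})$. Since $t^{-\mathcal N}\delta\to0$, we conclude that
\[
\delta=-\mathcal If,\qquad\text{where}\qquad\mathcal If(t):=\int_t^\infty(t/\tau)^{\mathcal N}f(\tau)\,\frac{d\tau}\tau.
\]
By \eqref{linear}, the operator $\mathcal I$ preserves the class $O(t^{-\gamma})$ for each $\gamma>0$. Thus $\delta=O(t^{-1/2})$.

Now let $\operatorname{Re}\gamma>0$. Let $h$ be continuous and $2\pi$-periodic with mean $\bar h$, and let $\tilde h$ be a periodic primitive of $h-\bar h$. An integration by parts gives
\[
\mathcal I(t^{-\gamma}h)=t^{-\gamma}\int_0^\infty e^{-s(\mathcal N+\gamma)}\bar h\,ds-t^{-\gamma-1}\tilde h+\mathcal I\big(t^{-\gamma-1}(\mathcal N+\gamma+1)\tilde h\big).
\]
By iterating this identity, we see that if $f=O(t^{-1/2})$ has an expansion of order $n$, then so does $\mathcal If$.

Suppose that $\delta$ has an expansion of order $n$. We know this for $n=1$. Since $\delta=O(t^{-1/2})$, the term $\mathcal P(\delta)$ has an expansion of order $n+1$. So does the other term in $f$. To see this, expand $R$ in $\e$, substitute the expansion of $\delta$ into the polynomial coefficients, and use that $t^{\pm A}$ is a finite sum of projections multiplied by factors $t^{i\omega}$. Hence $\delta=-\mathcal If$ has an expansion of order $n+1$. By induction, $\hat z$ has a complete expansion. Since $z=\hat z+O(t^{-1})$ is a regular function of $(\e,t,\hat z)$, the proposition follows.
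\end{proof}

\subsection{Specifying asymptotic data}

\begin{proposition}\label{odedata}
Two bounded solutions of \eqref{ode} with the same asymptotic data coincide. For each $\rho$, there are a $T$ and a smooth diffeomorphism $\Psi$ from $B_\rho$ onto an open subset of $\mathcal B$ with the following property. The solution with $z(T)=\Psi(\zeta)$ exists and is bounded on $[T,\infty)$, and it has asymptotic data $\zeta$.
\end{proposition}

\begin{proof}
The first statement is uniqueness for \eqref{compact} with data at $r=0$. For the second, choose $r_0$ so small that the averaging transformation can be inverted for $\hat z\in B_{2\rho}$ and $r\le r_0$, and that $\int_0^{r_0}\sup_{B_{2\rho}}\|\mathcal G\|\,dr<\rho$. For $\zeta\in B_\rho$, the solution of \eqref{compact} with $x=\zeta$ at $r=0$ then exists and stays in $B_{2\rho}$ on $[0,r_0]$. The map $\mathcal G$ is continuous, and it is smooth in $x$ with bounded derivatives. Hence the flow from $0$ to $r_0$ is a smooth diffeomorphism of $B_\rho$ onto an open set. Let $T:=r_0^{-4}$, and define $\Psi$ by composing this flow with $\Phi_{\ln T}$ and with the inverse of the averaging transformation at time $T$.
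\end{proof}

\section{Asymptotic analysis of the Gowdy equations}\label{pdeanalysis}

We return to \eqref{pde}. In order to apply Section~\ref{odeanalysis}, we must show that $z$ is bounded in $\mathcal B$. Lemma~\ref{decay} only controls one derivative. For the higher derivatives, we use the antisymmetry of $A_z$.

\subsection{Uniform bounds}

\begin{proposition}\label{bounded}
For every $H^k$ solution of \eqref{pde}, the curve $z$ is bounded in $\mathcal B$ on $[1,\infty)$.
\end{proposition}

\begin{proof}
All constants may depend on the solution. Let $q:=(\alpha,\beta)$ and $\Lambda:=1+\|q\|_{C^1}$. By \eqref{dexp} and Lemma~\ref{decay},
\[
\|q\|_1\le C,\qquad\Lambda\le C(1+\ln t).
\]
In particular, $\sup|w|$ and $\|y\|_0$ are bounded. By \eqref{Vsigma}, $|\sigma|\le Ct\sup|\xi|\,\|\eta\|_0\le C$. Since
\[
|V|^2-|\sigma|^2=\tr\big((V+\sigma)^2\big)=\tr(J^2)
\]
is constant, $V$ is bounded as well. Hence $\nu$ and $u$ are bounded, and $u-V=O(t^{-1/2})$ by \eqref{uexp}. The equation for $\psi$ in \eqref{system} now shows that $\psi$ is bounded.

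It remains to estimate $\|q\|_k$. In the rest of the proof, $F$ and $W$ stand for their last two components. Consider \eqref{f} and \eqref{uexp}. Up to the projection $\Pi$, the expressions $f_1$ and $\e^{-1}(f_1-f_1|_{\e=0})$ are smooth functions of $w$ and of finitely many bounded parameters. The expressions $f_2$ and $\e^{-1}(f_2-f_2|_{\e=0})$ are polynomials of degree at most two in $(y,w_\theta)$, with such functions as coefficients. Since $\sup|w|$ is bounded, the Moser estimates for products and compositions \cite{taylor} give
\begin{gather*}
\|F(\e,t,z)\|_{C^1}\le C\Lambda^2,\\
\|F(\e,t,z)\|_k+\e^{-1}\|F(\e,t,z)-F(0,t,z)\|_k\le C\Lambda^2(1+\|q\|_k).
\end{gather*}
Next, $F(0,\tau,z)$ depends on $z$ only through $q$. It is the sum of a bounded linear map of $q$ and a cubic term $\mathcal T(q,q,q)$, where, uniformly in $\tau$,
\[
\|\mathcal T(q_1,q_2,q_3)\|_k\le C\sum_i\|q_i\|_k\prod_{j\ne i}\|q_j\|_{C^1}.
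\]
By integration in $\tau$, the same holds for $W$. Therefore
\[
\|W\|_k\le C\Lambda^2\|q\|_k,\qquad\|D_zW\,F\|_k\le C\Lambda^4(1+\|q\|_k).
\]
Let $\hat q:=q-\e^2W$. For large $t$ we have $\|q\|_k\le2\|\hat q\|_k$. Moreover, $A_zq=A_z\hat q+\e^2A_zW$, and $\|A_z\|\le C\|q\|_1^2\le C$. Thus \eqref{hat}, which holds for all solutions, gives
\[
\|t\,\partial_t\hat q-A_z\hat q\|_k\le Ct^{-1/2}\Lambda^4(1+\|\hat q\|_k).
\]
Since $A_z$ is antisymmetric on $H^k_0\times H^k_0$, we obtain
\[
\partial_t\|\hat q\|_k^2\le Ct^{-3/2}(1+\ln t)^4\big(1+\|\hat q\|_k^2\big)
\]
for large $t$. The coefficient is integrable, so $\hat q$ and $q$ are bounded.
\end{proof}

\subsection{Asymptotic estimates}

\begin{proof}[Proof of Theorem~\ref{asymptotics}]
By Propositions~\ref{bounded} and \ref{odeexp}, $z$ has asymptotic data $\zeta=(\psi_\infty,v,a,b)$ and a complete expansion. In particular,
\begin{equation}\label{zlead}
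(\psi,V,\alpha,\beta)=\big(\psi_\infty,\,v,\,t^{-\ad S_a}a,\,t^{-\ad S_b}b\big)+O(t^{-1/2}).
\end{equation}
We have $\dot\psi=\psi X$, where $X=(u-V)/t$ is integrable and takes values in $\fg$. Since $G$ is closed, it follows that
\begin{equation}\label{group}
\psi_\infty\in\psi(t)G.
\end{equation}
Thus $\psi_\infty\in G$. After changing the frame by a constant element of $K$, we may assume that $\psi_\infty=p^{1/2}$, where $p\in N$. We show that $(p,v,a,b)$ are asymptotic data for $M$.

The rotation $t^{-\ad S_a}$ does not change $S_a$. Hence \eqref{uexp}, \eqref{totalspin} and \eqref{zlead} give $\sigma\to S_a+S_b$. Letting $t\to\infty$ in $J=\psi(V+\sigma)\psi^{-1}$, we obtain \eqref{charge}. It follows that $g_\infty=t^Jp^{1/2}$. Therefore $g=g_\infty\phi$, where $\phi:=p^{-1/2}\psi$, and
\begin{equation}\label{chi}
e^{2\chi}=\phi\,e^{2\xi}\phi^T.
\end{equation}
Thus $\chi$ is a smooth function of $(\phi,\xi)=(1,0)+O(t^{-1/2})$. The quantities
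\[
\phi,\qquad\xi=\e w,\qquad\dot\phi=\e^2\phi(u-V),\qquad\xi_t=\e y+\e^3(f_1-\tfrac12w)
\]
have complete expansions, because $z$ does. By Taylor's theorem and the chain rule, $(\chi,\chi_t)$ has a complete expansion in $H^k\times H^{k-1}$. Moreover, $\chi_t=\e y+O(t^{-1})$, which together with \eqref{zlead} gives the estimate for $\chi_t$ in \eqref{leading}.

To find the leading term of $\chi$, we need that of $\phi-1$. By \eqref{uexp},
\[
\dot\phi=-\tfrac23t^{-3/2}\av{[w,[w,y]]}+O(t^{-2}).
\]
By \eqref{waves} and \eqref{zlead}, the mean on the right is an oscillatory function, up to an error $O(t^{-1/2})$. Replacing its periodic coefficients by their means changes the integral from $t$ to $\infty$ by $O(t^{-3/2})$, as one sees by integrating by parts. This replacement amounts to averaging independently over the arguments of $a$ and $b$. The mixed terms are linear in $a$ or in $b$, so they disappear. Consequently,
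\begin{align*}
\phi&=1+\frac23\int_t^\infty\tau^{-3/2}\Big(\tau^{-\ad S_a}\av{[a,[a,a']]}+\tau^{-\ad S_b}\av{[b,[b,b']]}\Big)d\tau+O(t^{-1})\\
&=1+t^{-1/2}\big(t^{-\ad S_a}c_a+t^{-\ad S_b}c_b\big)+O(t^{-1}).
\end{align*}
Inserting this into \eqref{chi}, we get $\chi=t^{-1/2}\chi_1+O(t^{-1})$ in $H^k$. This proves \eqref{leading}.

For uniqueness, let $(p,v,a,b)$ be any asymptotic data for $M$. By \eqref{charge}, $g_\infty=t^Jp^{1/2}$. Hence $p$ is the limit of $t^{-J}M(t^{-J})^T$, and $v$ is the symmetric part of $p^{-1/2}Jp^{1/2}$. Thus $p$, $v$ and $\chi$ are determined by $M$. By Lemma~\ref{unique}, so are the periodic coefficients of $\chi_1$. Their sum is $a(t+\theta)+b(t-\theta)+c_a+c_b$. This determines $a$ and $b$, since they have zero mean.
\end{proof}

\subsection{Diffeomorphism between Cauchy data and asymptotic data}

\begin{proof}[Proof of Theorem~\ref{diffeo}]
By the polar decomposition, the map $(p,v,a,b)\mapsto(p^{1/2},v,a,b)$ induces a diffeomorphism from $\mathcal D_k$ to $\mathcal Z/K$. We identify the two spaces. The previous proof shows that $\mathcal S$ assigns to a solution the orbit of the asymptotic data $\zeta$ for $z$.

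Suppose that two solutions have the same asymptotic data. We can then choose their adapted frames so that they have the same $\zeta$. By Propositions~\ref{bounded} and \ref{odedata}, the solutions coincide. Thus $\mathcal S$ is injective.

Fix $\rho$, and let $T$ and $\Psi$ be as in Proposition~\ref{odedata}. The relation \eqref{group} holds for every bounded solution of \eqref{system}. Hence $\Psi(\zeta)\in\mathcal Z$ if and only if $\zeta\in\mathcal Z$. By uniqueness, $\Psi$ commutes with $K$. It therefore induces a diffeomorphism from $\mathcal U_\rho:=(B_\rho\cap\mathcal Z)/K$ onto an open subset of $\mathcal Z/K$. We compose it with $\Theta_T$, and with the evolution from time $T$ to time $1$. By Lemmas~\ref{global} and \ref{correspondence}, the result is a diffeomorphism $\Omega_\rho$ from $\mathcal U_\rho$ onto an open subset of $\mathcal C_k$, and $\mathcal S\circ\Omega_\rho$ is the identity.

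The open sets $\mathcal U_\rho$ exhaust $\mathcal D_k$. Thus $\mathcal S$ is bijective, and its inverse is a local diffeomorphism. This proves the first statement. The second follows because Definition~\ref{data} does not depend on $k$.
\end{proof}

We finish this section by writing out the result for $\mathbb T^3$-Gowdy spacetimes.

\begin{example}
Let $G=\mathrm{SL}_2(\R)$. Identify $\mathbb C$ with $\fp$ by
\[
x_1+ix_2\mapsto\frac12\begin{pmatrix}x_1&x_2\\x_2&-x_1\end{pmatrix}.
\]
If $a(x)=\sum_na_ne^{inx}$, then $\ad S_a$ is multiplication by $-is_a$, where $s_a:=\sum_nn|a_n|^2$. Thus $s_a$ measures the net circular polarization of the wave, and
\[
\chi_1=e^{is_a\ln t}\big(a(t+\theta)+c_a\big)+e^{is_b\ln t}\big(b(t-\theta)+c_b\big),\qquad 2\tr(J^2)=v\bar v-(s_a+s_b)^2.
\]
If $v=0$, the orbit $g_\infty g_\infty^T$ is a point. Otherwise it is a circle, a horocycle or a curve equidistant from a geodesic, according to whether $\tr(J^2)$ is negative, zero or positive. These are the four cases of \cite{R04}. If $p$ is diagonal and $v$, $a$ and $b$ are real, then all the commutators vanish, and we recover the data of \cite{jurke,R05}.
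\end{example}

\section{Gowdy metrics in the expanding direction}\label{application}

\subsection{Asymptotic expansion for the conformal factor}

\begin{proof}[Proof of Theorem~\ref{spacetime}]
The equations \eqref{constraints} say that $\partial_\pm\lambda=2\ell_\pm^2$. By \eqref{cone}, they are locally integrable, and $t\av{(M_t,M_\theta)_N}$ is constant. A periodic solution exists if and only if this constant vanishes. By \eqref{zlead}, we have in every Sobolev norm
\begin{equation}\label{flux}
t\,(M_t,M_\theta)_N=y\cdot w_\theta+O(t^{-1/2})=|a'(t+\theta)|^2-|b'(t-\theta)|^2+O(t^{-1/2}).
\end{equation}
Hence the condition is \eqref{matching}. Moreover, \eqref{flux} gives the $\theta$ derivative of \eqref{lambda}. It remains to consider the mean, which satisfies $\av\lambda'=4tE$.

By \eqref{energy} and \eqref{virial},
\begin{align*}
\big(tE+\tfrac12Z\big)'+\frac Z{2t}&=\tfrac12\av{X_0\cdot(\sB-1)X_0-X_1\cdot(\sB-1)X_1}-\frac1{2t^2}u\cdot\av\sB u\\
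&=\frac1{6t^2}\av{|[w,y]|^2-|[w,w_\theta]|^2}-\frac{|v|^2}{2t^2}+O(t^{-5/2})\\
&=\frac2{3t^2}\av{[w,\alpha']\cdot[w,\beta']}-\frac{|v|^2}{2t^2}+O(t^{-5/2}).
\end{align*}
We integrate this from $t$ to $\infty$. By \eqref{xieq}, $Z$ is the derivative of $\frac12\av{|\xi|^2}=O(t^{-1})$. Hence the integral of $Z/t$ is $O(t^{-2})$. As in the proof of Theorem~\ref{asymptotics}, we may insert \eqref{zlead} and average independently over the arguments of the two waves, at the cost of an error $O(t^{-3/2})$ in the integral.

Two terms survive this averaging. The term $[\alpha,\alpha']\cdot[\beta,\beta']$ gives $S_a\cdot S_b$. By \eqref{parts}, the term
\[
[\beta,\alpha']\cdot[\alpha,\beta']=-\alpha'\cdot(\ad\beta\,\ad\beta')\alpha
\]
gives $\frac12S_a\cdot S_b$. Since $Z\to0$ and $tE\to\av{|a'|^2+|b'|^2}$, we conclude that
\[
tE+\tfrac12Z=\av{|a'|^2+|b'|^2}+\frac{|v|^2-2S_a\cdot S_b}{2t}+O(t^{-3/2}).
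\]
One more integration yields
\[
\av\lambda=4\av{|a'|^2+|b'|^2}\,t+2\big(|v|^2-2S_a\cdot S_b\big)\ln t+\text{const}+O(t^{-1/2}),
\]
which is the mean of \eqref{lambda}. The last statement follows from Theorem~\ref{diffeo}, since $M$ determines $\lambda$ up to an arbitrary additive constant.
\end{proof}

\subsection{Generic behavior of the wave map}

\begin{proof}[Proof of Theorem~\ref{generic}]
Let $c(s):=e^{sJ}p\,(e^{sJ})^T$. Then $c(\ln t)=g_\infty g_\infty^T$, so that
\[
d\big(M(t,\theta),c(\ln t)\big)=|\chi(t,\theta)|=O(t^{-1/2}).
\]
The solutions of \eqref{pde} which are independent of $\theta$ are the geodesics of $N$, possibly constant, with affine parameter $s=\ln t$. They are characterized by the condition that $\bar M_s\bar M^{-1}$ is constant. For the curve $c$ we have
\[
\tfrac12c_sc^{-1}=g_\infty vg_\infty^{-1},\qquad\tfrac12\partial_s(c_sc^{-1})=g_\infty[S_a+S_b,v]g_\infty^{-1}.
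\]
Thus $c$ is constant if and only if $v=0$, and it is a geodesic if and only if $[S_a+S_b,v]=0$. This shows that the two conditions are sufficient.

Conversely, suppose that $d(c(s),\bar c(s))\to0$ for a geodesic $\bar c$. As $s_0\to\infty$, the geodesics
\[
s\mapsto e^{-s_0J}\,\bar c(s_0+s)\,(e^{-s_0J})^T
\]
converge locally uniformly to $c$. Hence $c$ is a geodesic, and it is constant if $\bar c$ is constant. This shows that the conditions are necessary.

By Theorems~\ref{diffeo} and \ref{spacetime}, it remains to prove that the condition $[S_a+S_b,v]\ne0$ is open and dense among the smooth data which satisfy \eqref{matching}. It is clearly open. To prove density, first approximate $a$ and $b$ by trigonometric polynomials which satisfy \eqref{matching}. If $a$ and $b$ are non-zero, this is done by truncating both and rescaling one of them. Let $n$ be larger than their degrees, choose $X,Y\in\fp$ with $[X,Y]\ne0$, and add
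\[
\delta(X\cos nx+Y\sin nx)
\]
to both $a$ and $b$. This preserves \eqref{matching}, and it adds $2n\delta^2[X,Y]$ to $S_a+S_b$. We can thus arrange that $S_a+S_b\ne0$, with $\delta$ arbitrarily small. A non-zero antisymmetric matrix does not commute with all trace free symmetric matrices. Therefore an arbitrarily small change of $v$ gives $[S_a+S_b,v]\ne0$.
\end{proof}

\end{document}
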